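# Uniform boundedness of torsion on abelian varieties over function fields of positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the uniform boundedness conjecture for abelian varieties of every dimension over function fields of characteristic $p>0$, including the $p$-primary torsion. The main tool is a construction of partial Frobenius maps on arbitrary abelian varieties. It gives an Arakelov inequality in characteristic $p$, valid after a purely inseparable isogeny that is bijective on rational points.

## 1. Introduction

Let $K$ be the function field of a curve over an algebraically closed field $k$. Let $A/K$ be an abelian variety of dimension $g$ whose $K/k$-trace is zero. The geometric uniform boundedness conjecture predicts that $\#A(K)_{\rm tors}$ is bounded in terms of $g$ and $K$.

**Previous results.** For elliptic curves the conjecture goes back to Levin [Le]. In characteristic $p$, Cojocaru–Hall [CH] and Poonen [Po] gave bounds in terms of the genus and the gonality respectively.

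In characteristic $0$, Bakker–Tsimerman [BT] treated real multiplication, and Looper–Yap [LY] proved the full conjecture. Gao–Gu [GG] gave a second proof with explicit bounds. Both proofs of the full conjecture use the Arakelov inequality of Faltings and Deligne, which is false in characteristic $p$. Looper and Yap suggest that a conjecture of Hindry and Pacheco might replace it. The characteristic $p$ results of [GG] concern $g=1$. The note [DA] treats everywhere good reduction in characteristic $0$, and remarks that its method can be adapted to characteristic $p$.

In characteristic $p$ and higher dimension, Cadoret–Tamagawa [CT] bounded $\ell$-primary torsion in one-parameter families. Ambrosi–D'Addezio [AD] proved that $A(K^{\rm perf})_{\rm tors}$ is finite for each traceless $A$ when $k=\overline{\mathbb F}_p$, where $K^{\rm perf}$ is the perfect closure. To my knowledge, the conjecture was open in characteristic $p$ for every $g\ge2$.

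**New results.**

**Theorem A.** *Let $k$ be algebraically closed of characteristic $p>0$, and let $K$ be the function field of a curve of gonality $d$ over $k$. Every abelian variety $A/K$ of dimension $g$ with $\mathrm{Tr}_{K/k}A=0$ satisfies*
$$\#A(K^{\rm perf})_{\rm tors}\le C(gd)\,p^{64(gd)^3},$$
*where $C(gd)$ is effectively computable and depends only on $gd$.*

There is no hypothesis on $p$, the polarization, the reduction or the $p$-rank. I do not know whether the dependence on $p$ can be removed.

**Corollary B.**

1. *If $[K:\mathbb F_p(t)]=d$, then every abelian variety $A/K$ of dimension $g$ satisfies $\#A(K)_{\rm tors}\le C'(g,d)\,p^{64(gd)^3}$.*
2. *If $K$ is any finitely generated field of characteristic $p$, then $\#A(K^{\rm perf})_{\rm tors}$ is bounded in terms of $K$ and $\dim A$.*

The following theorem replaces the Arakelov inequality. For a semistable abelian variety $A$, write $\omega_A$ for its Hodge vector bundle and $h(A)=\deg\omega_A$ for its Faltings height.

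**Theorem C.** *Let $K$ be as in Theorem A, and let $A/K$ be any abelian variety of dimension $g$. Let $K'=k(B)$ be a finite Galois extension over which $A$ is semistable, with set of bad places $S\subset B$. Let $g_B$ be the genus of $B$, and put*
$$c=2g_B+\#S,\qquad a=(g+1)\,p^{g-1}c.$$
*There is a purely inseparable $K$-isogeny $A'\to A$ such that $A'(K)\to A(K)$ is bijective and*
$$h(A'_{K'})\le ga.$$
*Moreover, every subsheaf of $\omega_{A'}\oplus\omega_{A'^\vee}$ on $B$ has degree at most $3ga$.*

Bakker–Shankar–Tsimerman [BST] bound the height up to $p$-power isogeny over a fixed base curve. We need two further features: linearity in $c$, and the preservation of rational points. The second lets us treat $p$-primary torsion together with all other torsion.

**Method.** The starting point is an idea of Asvin G., He and Shankar [GHS]. On a Hilbert modular surface at a split prime, they factor Frobenius as $\pi_1\pi_2$. Each factor multiplies one part of the Faltings height by $p$ and fixes the other. They then compare global degrees with local contributions.

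Their factorization comes from real multiplication. We show that a large height by itself forces such a factorization, and we run it backwards to lower the height (§3). Height-one subgroups were related to slopes of the Hodge bundle, and to descent of points, by Rössler [Ro] and Yuan [Yu].

Once the height is small, the local contributions to a determinant of theta functions exceed its global degree (§§4–5). This follows the strategy of Hindry–Silverman [HS], developed in [LY] and [GG]. The treatment of non-semistable places in [GG] requires tame ramification, and Lemma 5.2 handles the wild case.

## 2. Conventions and standard facts

The field $k$ is algebraically closed of characteristic $p$. For $A$ semistable over $K'=k(B)$, let $\mathcal A/B$ be the identity component of the Néron model, so that $\omega_A=(\operatorname{Lie}\mathcal A)^\vee$. Subbundles are saturated, so they are determined by their generic fibres. Frobenius maps are denoted by $F$. We write $K'_w$ for the completion at $w\in B$ and $O_w$ for its valuation ring.

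**(F1)** One has $h(A)=h(A^\vee)\ge0$. The Hodge line bundle is ample on the moduli scheme of principally polarized abelian varieties with level $\ell\ge3$ structure, $p\nmid\ell$. See [MB, IX, XI] and [FC, V.2].

**(F2) Zarhin's trick** [MB, IX.1]. Let $(H,\lambda)$ be a polarized abelian variety over a field. Then $(H\times H^\vee)^4$ has a principal polarization whose pullback under some isogeny $H^8\to(H\times H^\vee)^4$ is $\lambda^{\oplus8}$. Both are defined over that field.

**(F3)** The Kodaira–Spencer map has logarithmic poles: it maps $\omega_A$ to $\operatorname{Lie}(\mathcal A^\vee)\otimes\Omega_B(S)$. See [FC, III.9, IV.5.7]. The general case follows from the principally polarized case by (F2).

**(F4) Raynaud uniformization** [BL], [FC, II–III]. Over $K'_w$ one has $A^{\rm an}=G^{\rm an}/Y$. Here $G$ is an extension of an abelian scheme $\mathcal B/O_w$ by a split torus $T$ of rank $r$, and $Y\subset G(K'_w)$ is a lattice of rank $r$. The formal completions of $G$ and $\mathcal A$ along the special fibre agree. The group $G(K'_w)=G(O_w)T(K'_w)$ surjects onto $A(K'_w)$. One has $r>0$ exactly when $w\in S$.

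**(F5) Bézout.** Let $V$ be an irreducible subvariety of a projective variety with an ample class $L$. Let $V_i$ be the components of the intersection of $V$ with any family of effective Cartier divisors numerically equivalent to $L$. Then $\sum_i\deg_LV_i\le\deg_LV$. This follows by induction on $\dim V$, cutting with a member of the family that does not contain $V$.

## 3. Partial Frobenius maps

### 3.1 Construction

Let $A$ be an abelian variety over a function field $K$, and write $\Omega_K=\Omega^1_{K/k}$. The sequence
$$0\to\mathcal O_A\otimes\Omega_K\to\Omega^1_{A/k}\to\Omega^1_{A/K}\to0$$
has connecting map $\mathrm{KS}:H^0(\Omega^1_{A/K})\to\operatorname{Lie}(A^\vee)\otimes\Omega_K$.

Each $m\in\ker\mathrm{KS}$ has a unique lift $\tilde m\in H^0(\Omega^1_{A/k})$ with $0^*\tilde m=0$. By uniqueness, $m\mapsto\tilde m$ is $K$-linear and commutes with pullback by homomorphisms and with separable base change. In particular $\tilde m$ is *additive*: its pullback under addition is $\mathrm{pr}_1^*\tilde m+\mathrm{pr}_2^*\tilde m$.

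Since $m$ is closed, $d\tilde m$ is a section of $\Omega_K\otimes\Omega^1_{A/K}\subset\Omega^2_{A/k}$. Call it $\nabla m$. The operator $\nabla$ satisfies the Leibniz rule.

A subspace $M\subset H^0(\Omega^1_{A/K})$ is **admissible** if:

1. $\mathrm{KS}(M)=0$;
2. $\nabla M\subset\Omega_K\otimes M$;
3. $M^\perp\subset\operatorname{Lie}A$ is stable under $p$-th powers;
4. $P^*\tilde m=0$ for all $m\in M$ and $P\in A(K)$.

Let $V$ be the transpose of the linearized $p$-th power map $F^*\operatorname{Lie}A\to\operatorname{Lie}A$. Condition (3) says that $V(M)\subset F^*M$. Thus sums and intersections of admissible subspaces are admissible.

**Proposition 3.1.** *If $M$ is admissible, there are an abelian variety $A'/K$ and a factorization of its relative Frobenius*
$$A'\xrightarrow{\ \pi_1\ }A\xrightarrow{\ \pi_2\ }A'^{(p)}$$
*such that $\ker\pi_2$ is the height-one subgroup with Lie algebra $M^\perp$, and $\pi_1$ is bijective on $K$-points.*

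*Proof.* Put $\mathfrak h=M^\perp$, and let $\pi_2:A\to A_1$ be the quotient by the corresponding height-one subgroup. Then $\mathcal O_{A_1}\subset\mathcal O_A$ is the sheaf of functions killed by $\mathfrak h$.

Choose $t\in K\setminus K^p$. The forms $dt$ and $\tilde m$, for $m\in M$, span a subbundle of $\Omega^1_{A/k}$ of rank $1+\dim M$. So locally on $A$ there is a derivation $\partial$ with
$$\partial t=1,\qquad\langle\tilde m,\partial\rangle=0\quad(m\in M),\tag{3.1}$$
and it is unique modulo $\mathfrak h\otimes\mathcal O_A$.

For $\xi\in\mathfrak h$, the bracket $[\partial,\xi]$ kills $t$. By (2), it also satisfies $\langle\tilde m,[\partial,\xi]\rangle=-d\tilde m(\partial,\xi)=0$. Hence $[\partial,\xi]\in\mathfrak h\otimes\mathcal O_A$, and $\partial$ preserves $\mathcal O_{A_1}$. The local choices therefore glue to a derivation $\partial$ of $\mathcal O_{A_1}$ extending $d/dt$.

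Let $P\in A(K)$. By (4), the tangent vector $f\mapsto d(f(P))/dt$ at $P$ satisfies (3.1). So $(\partial f)(P)=d(f(P))/dt$ for $f\in\mathcal O_{A_1}$, and the ideal of $\pi_2(P)$ is $\partial$-stable. Taking $P=0$, we see that the $K$-linear vector field $\partial^p$ on $A_1$ vanishes at the origin. Hence $\partial^p=0$.

By Cartier descent, $A_1=A_0\otimes_{K^p}K$ with $\mathcal O_{A_0}=\ker\partial$, and every $\pi_2(P)$ comes from $A_0(K^p)$. The pointed variety $A_0$ is an abelian variety, because it becomes one over $K$.

Let $A'/K$ have structure sheaf $\mathcal O_{A_0}^{1/p}$. Then $A'^{(p)}=A_1$, and the inclusion $\mathcal O_A^p\subset\mathcal O_{A_0}$ defines $\pi_1$. The unique point of $A'$ above $P$ has residue field $(K^p)^{1/p}=K$. ∎

### 3.2 Change of height

In §§3.2–3.3, $A$ is semistable over $K'=k(B)$, and admissibility refers to the field $K'$. Write $\omega=\omega_A$, $\mathfrak l=\operatorname{Lie}(\mathcal A^\vee)$ and $\Omega=\Omega_B(S)$. Thus $\deg\Omega=c-2$.

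**Lemma 3.2.** *Let $\mathfrak h\subset\operatorname{Lie}\mathcal A$ be a subbundle stable under $p$-th powers, and let $A_1$ be the corresponding quotient of $A$. Then*
$$h(A_1)=h(A)-(p-1)\deg\mathfrak h.\tag{3.2}$$
*If moreover $A_1=A'^{(p)}$ and $M=\mathfrak h^\perp\subset\omega$, then*
$$h(A')=\tfrac1p\deg M+\deg(\omega/M)=h(A)-\bigl(1-\tfrac1p\bigr)\deg M.\tag{3.3}$$

*Proof.* Let $\mathcal G\subset\mathcal A$ be the finite flat height-one subgroup with Lie algebra $\mathfrak h$. The quotient $\mathcal A/\mathcal G$ is semiabelian, so it equals $\mathcal A_1$. Write $F_{\mathcal A}=\psi\pi$, where $\pi$ is the quotient map. Since $\pi^{(p)}\psi=F_{\mathcal A_1}$, we get a complex
$$0\to\mathfrak h\to\operatorname{Lie}\mathcal A\xrightarrow{d\pi}\operatorname{Lie}\mathcal A_1\xrightarrow{d\psi}F^*\mathfrak h\to0.$$
On each fibre $\ker\psi$ has order $p^{g-\operatorname{rk}\mathfrak h}$, so $\dim\ker d\psi\le g-\operatorname{rk}\mathfrak h$. The complex is therefore exact, which gives (3.2). For (3.3), use $h(A_1)=p\,h(A')$ and $\deg\mathfrak h=\deg M-h(A)$. ∎

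Formula (3.3) is our counterpart of the height formula in [GHS].

**Lemma 3.3.** *Let $m$ be a section of $\omega$ near $w\in B$ with $\mathrm{KS}(m)=0$. Then $\nabla m$ is regular at $w$. For every $P\in A(K')$, the form $P^*\tilde m$ is a section of $\Omega$ near $w$.*

*Proof.* Work over $O_w=k[[t]]$. Since $t$ is a $p$-basis, Kähler differentials over $k$ agree with continuous ones.

Suppose $\tilde m$ has a pole of order $j\ge1$ along the special fibre $\mathcal A_w$. Its image in $\Omega^1_{\mathcal A/O_w}$ is regular. Therefore $t^j\tilde m$ reduces modulo $t$ to $f\,dt$, with $f$ a nonzero regular function on $\mathcal A_w$. By additivity, $f$ is a homomorphism $\mathcal A_w\to\mathbb G_a$. This is impossible for a semiabelian variety.

So $\tilde m$ is regular on $\mathcal A$. Hence $\nabla m$ is regular, and so is $P^*\tilde m$ for $P\in\mathcal A(O_w)$. This settles the case $w\notin S$.

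Let $w\in S$. The map $P\mapsto P^*\tilde m$ is additive. By (F4), it remains to treat $P=u(x_0)$, where $x_0\in K_w'^\times$ and $u:\mathbb G_m^{\rm an}\to A^{\rm an}$ comes from a cocharacter of $T$. We have
$$u^*\tilde m=\alpha\,dx/x+f(x)\,dt,$$
with $\alpha\in O_w$ and $f$ a Laurent series. Additivity gives $f(xy)=f(x)+f(y)$, so $f=0$. Thus $P^*\tilde m=\alpha\,dx_0/x_0$ has at most a simple pole. ∎

### 3.3 Large height forces a partial Frobenius

Call a vector bundle on $B$ **$b$-bounded** if it has a filtration whose quotients are line bundles of degree at most $b$. This includes the zero bundle. The property passes to subsheaves and extensions. If $E$ is $b$-bounded, then $F^*E$ is $pb$-bounded.

**Lemma 3.4.** *Suppose $E$ has rank $r$ and all its line subbundles have degree at most $b\in\mathbb Z$. Then $\deg E\le r(b+g_B)$, and $E$ is $(b+2(r-1)g_B)$-bounded.*

*Proof.* If $\deg E>r(b+g_B)$, Riemann–Roch gives a nonzero map to $E$ from a line bundle of degree $b+1$. This proves the first claim.

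Now let $L\subset E$ be a line subbundle of maximal degree. Apply the first claim to the rank two subbundles containing $L$. It shows that line subbundles of $E/L$ have degree at most $\deg L+2g_B$. Induct on $r$. ∎

**Proposition 3.5.** *Suppose $\omega$ has no admissible subbundle of positive degree. Then $\mathfrak l$ is $gc$-bounded and $\omega$ is $(g+1)p^{g-1}c$-bounded.*

*Proof. Step 1.* Let $W\subset\mathfrak l$ be a line subbundle of maximal degree $b$, and suppose $b>c$. The $p$-th power map $F^*W\to\mathfrak l$ vanishes, since $pb>b$. So $W$ defines a subgroup $\alpha_p\subset A^\vee$. Put $A'=(A^\vee/\alpha_p)^\vee$. By (3.2) and (F1),
$$h(A')=h(A)-(p-1)b.$$

The dual isogeny $\pi_1:A'\to A$ has kernel $\alpha_p$. Hence $F_{A'}=\pi_2\pi_1$ for an isogeny $\pi_2:A\to A'^{(p)}$ whose kernel is killed by Frobenius. Let $M\subset\omega$ be the line subbundle with generic fibre
$$(\operatorname{Lie}\ker\pi_2)^\perp=\pi_2^*H^0(\Omega^1_{A'^{(p)}/K'}).$$
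It satisfies (3). The Kodaira–Spencer map of $A'^{(p)}$ is zero, so $M$ satisfies (1) and (2) by functoriality. By (3.3), $\deg M=pb>\deg\Omega$, so Lemma 3.3 gives (4).

This contradicts the hypothesis. Thus $b\le c$, and $\mathfrak l$ is $gc$-bounded by Lemma 3.4.

*Step 2.* For $i\ge0$ put $a_i=(g+1)p^ic$. Let $U_i$ be the smallest subbundle of $\omega$ such that $\omega/U_i$ is $a_i$-bounded. It exists because $\omega/(U\cap U')$ embeds in $\omega/U\oplus\omega/U'$. By minimality, every map from $U_i$ to an $a_i$-bounded bundle is zero.

Put $U_{-1}=\omega$, and suppose $U_{g-1}\ne0$. The chain $U_{-1}\supset\dots\supset U_{g-1}$ consists of $g+1$ nonzero subbundles. So $M:=U_{i-1}=U_i$ for some $0\le i\le g-1$. The four bundles
$$\mathfrak l\otimes\Omega,\qquad\Omega\otimes(\omega/M),\qquad F^*(\omega/M),\qquad\Omega$$
are $a_i$-bounded. For the middle two, note that $\omega/M$ is zero if $i=0$ and is $a_{i-1}$-bounded otherwise.

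By (F3) and Lemma 3.3, the operations $\mathrm{KS}$, $\nabla$, $V$ and $m\mapsto P^*\tilde m$ induce, in turn, $\mathcal O_B$-linear maps from $M$ to these four bundles. All of these maps vanish, so $M$ is admissible.

Every quotient line bundle of $M$ has degree greater than $a_i\ge g_B$. Lemma 3.4, applied to $M^\vee$, gives $\deg M>0$. This is a contradiction, so $U_{g-1}=0$. ∎

**Proof of Theorem C.** Suppose $\omega$ has an admissible subbundle of positive degree. For subbundles $M,M'$ we have
$$\deg(M+M')^{\rm sat}+\deg(M\cap M')\ge\deg M+\deg M'.$$
So the admissible subbundles of maximal degree are closed under saturated sums. The largest of them is stable under $\mathrm{Gal}(K'/K)$, and therefore descends to an admissible subspace over $K$.

Proposition 3.1 gives a purely inseparable $K$-isogeny $A'\to A$ that is bijective on $K$-points. By (3.3) it strictly lowers the height over $K'$. Heights are nonnegative integers, and isogenies preserve semistability and $S$. After finitely many steps we reach an $A'$ to which Proposition 3.5 applies.

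Subsheaves of $\omega_{A'}$ then have degree at most $ga$. A subbundle $U\subset\omega_{A'^\vee}=\mathfrak l^\vee$ has degree $h(A')+\deg U^\perp\le ga+g^2c\le2ga$. Adding these two bounds gives the last assertion. ∎

## 4. Theta functions

Let $X$ be a principally polarized semistable abelian variety of dimension $\delta$ over $K'=k(B)$. Over $\overline{K'}$, choose a symmetric rigidified line bundle $\Theta$ representing the polarization. Put $E_n=H^0(X_{\overline{K'}},\Theta^n)$, and let $\theta$ span $E_1$.

### 4.1 Local structure

Fix a place of $\overline{K'}$ above $w\in B$. Let $\mathbb C_w$ be the completion, with valuation extending $\operatorname{ord}_w$. Using the canonical metric on $\Theta$, set
$$v(s,x)=-\log\|s(x)\|,\qquad v(s)=\inf_{x\in X(\mathbb C_w)}v(s,x)$$
for $s\in E_n\otimes\mathbb C_w$.

Translations preserve canonical metrics up to constants. So an element of the theta group of $\Theta^n$ shifts $v$ by a constant, and one of finite order preserves $v$.

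In (F4), the polarization identifies $Y$ with the character group of $T$. It gives $Y$ a positive definite integral form, the monodromy pairing. Let $\mathbb T=Y_{\mathbb R}/Y$, with flat distance $d$ and diameter $R_w$. At a good place, $\mathbb T$ is a point.

The valuation map of $G$ induces a homomorphism $\operatorname{trop}:X(\mathbb C_w)\to\mathbb T$ with image $Y_{\mathbb Q}/Y$. It maps $X[N]$ onto $\mathbb T[N]$ for $p\nmid N$. It maps $X(K'_w)$ into $Y^*/Y$, where $Y^*$ is the dual lattice. For $u\in Y_{\mathbb Q}/Y$, put
$$\varphi_s(u)=\inf_{\operatorname{trop}x=u}v(s,x).$$

The next lemma is the standard Fourier expansion of theta functions; see [FC, II.4–5], [BL], [FRSS].

**Lemma 4.1.** *There are a coset $\Lambda_n\subset Y_{\mathbb Q}/Y$ of $\mathbb T[n]$ and a decomposition $E_n\otimes\mathbb C_w=\bigoplus_{z\in\Lambda_n}E_{n,z}$, with $\dim E_{n,z}=n^{\delta-r}$, such that*
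$$\varphi_s(u)=\min_z\Bigl(v(s_z)+\frac n2\,d(u,z)^2\Bigr)\quad\text{for }s=\sum s_z.\tag{4.1}$$
*In particular $v(s)=\min_zv(s_z)$. Also $\varphi_{ss'}=\varphi_s+\varphi_{s'}$.*

*Proof.* On $G^{\rm an}$, the bundle $\Theta$ becomes the pullback of a bundle $\mathcal M$ defining a principal polarization of $\mathcal B$. Above $u\in Y_{\mathbb Q}$, the canonical valuation is the model valuation of $\mathcal M$ plus $\frac12|u-u_0|^2$ plus a constant, for a fixed $u_0\in Y_{\mathbb Q}$.

Each fibre of trop is a translate of the generic fibre of the formal completion $\widehat{\mathcal X}$. This formal scheme is smooth with integral special fibre. So the infimum over a fibre is a Gauss valuation, which proves the last assertion.

A section has an expansion $\sum_{\chi\in Y}\sigma_\chi$ under $T$. Here $\sigma_\chi$ is a section of a $\mathrm{Pic}^0$-twist of $\mathcal M^n$, so it lies in a space of dimension $n^{\delta-r}$. The Gauss valuation is the minimum over the terms. Completing the square, the term $\sigma_\chi$ contributes
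$$b_\chi+\tfrac n2|u-u_0+\chi/n|^2$$
for some constant $b_\chi$.

Invariance under $Y$ means that one coefficient in each class of $Y/nY$ can be chosen freely, and determines the others in that class. Since $Y$ acts isometrically, $b_\chi$ is constant on each class. Grouping the terms by class gives (4.1). ∎

### 4.2 Global estimates

Given finitely many objects over $\overline{K'}$, choose a finite extension $K''/K'$ over which they are defined. Let $\sum^*$ denote the sum over the places of $K''$, each weighted by its ramification index over $K'$ divided by $[K'':K']$. The weights above each $w$ add up to $1$, and the product formula holds. Torsion points have canonical height zero, so
$${\sum}^*v(s,x)=0\quad\text{if $x$ is torsion and }s(x)\ne0.\tag{4.2}$$

For $s\ne0$ put $\operatorname{ht}(s)=-\sum^*v(s)$. This is invariant under scaling and subadditive under products. Put $\kappa=\operatorname{ht}(\theta)$.

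For $p\nmid N$, the theta group acts irreducibly on $E_{N^2}$ [Mu, §23]. So the translates of $[N]^*\theta$ span this space. Hence
$$E_{N^2}\text{ has a basis of sections of height }\kappa.\tag{4.3}$$

Sharper forms of the next lemma follow from Moret-Bailly's key formula; see [MB] and [dJS]. We give a direct proof.

**Lemma 4.2.** *One has $\ \frac18\sum_wR_w^2\le\kappa\le h(X)$.*

*Proof. Lower bound.* Let $p\nmid N$. By (F5), only $O(N^{2\delta-2})$ points of $X[N]$ lie on $\operatorname{div}\theta$. For any other $x\in X[N]$, formulas (4.1) and (4.2) give
$$\kappa\ge\tfrac12{\sum}^*d(\operatorname{trop}x,z)^2,$$
where $\Lambda_1=\{z\}$ at each place. Average over $x$ and let $N\to\infty$. This gives $\kappa\ge\frac12\sum_w\int_{\mathbb T}d(u,0)^2\,du$, for the Haar probability measure.

Choose $u_1$ with $d(u_1,0)=R_w$. Integrating $d(u,0)+d(u,u_1)\ge R_w$ gives $\int d(u,0)\,du\ge R_w/2$. Hence $\int d(u,0)^2\,du\ge R_w^2/4$.

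*Upper bound.* Let $q=p^m$. Over $\overline{K'}$, the iterated Cartier operator $F^m_*\Omega^\delta\to\Omega^\delta$ is surjective, and its kernel $\mathcal K$ is a translation-invariant vector bundle. Such a bundle is an iterated extension of elements of $\mathrm{Pic}^0$ [Mk, Theorem 4.17]. So $H^1(\mathcal K\otimes\Theta)=0$; compare [Ha].

Trivialize $\Omega^\delta$ by an invariant form $\eta$ over $K'$. We obtain a surjective $q^{-1}$-linear map $\mathcal C:E_q\to E_1$. We claim that
$$v(\mathcal Cs)\ge\frac{v(s)}q-\Bigl(1-\frac1q\Bigr)\operatorname{ord}_w\eta.$$
Replacing $\eta$ by $\alpha\eta$ multiplies $\mathcal C$ by $\alpha^{1/q-1}$, so we may assume $\operatorname{ord}_w\eta=0$. Each fibre of trop then has a smooth formal model on which $\eta$ generates $\Omega^\delta$. On that fibre the metric of $\Theta$ is a constant multiple of a model metric. The Cartier operator is defined on the formal model, so it preserves integral sections. This proves the claim. Summing over all places gives
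$$\kappa\le\operatorname{ht}(s)/q+h(X)\quad\text{whenever }\mathcal Cs\ne0.$$

Fix $N\ge2$ prime to $p$. Since $\Theta^{N^2}$ is very ample, $E_{N^2}E_j=E_{N^2+j}$ for all large $j$. By (4.3), $E_q$ is therefore spanned by sections of height at most $q\kappa/N^2+O(1)$, with $O(1)$ independent of $q$. One of these sections has $\mathcal Cs\ne0$. Letting $q\to\infty$ gives $\kappa\le\kappa/N^2+h(X)$. Now let $N\to\infty$. ∎

## 5. Torsion points lie on a divisor of bounded degree

In this section $K=k(t)$, and $A/K$ is a nonzero abelian variety. Choose $\ell\in\{3,5\}$ different from $p$. Put $K'=K(A[\ell])=k(B)$ and $e=[K':K]$. By Raynaud's criterion [SGA7, IX.4.7], $A$ is semistable over $K'$. Let $S\subset B$ be its set of bad places.

For $\tau\ne1$ in the inertia group $I_w\subset\mathrm{Gal}(K'/K)$, put $i(\tau)=\operatorname{ord}_w(\tau\varpi-\varpi)$, where $\varpi$ is a uniformizer. Define
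$$\begin{aligned}
a_w&=\max_{\tau\ne1}i(\tau),&b_w&=a_w&&(w\notin S),\\
a_w&=\max_{\tau\ne1}\bigl(i(\tau)-1\bigr),&b_w&=\max(a_w,1)&&(w\in S),
\end{aligned}$$
where an empty maximum is $0$. Put $\beta=\sum_wb_w$.

Riemann–Hurwitz gives $2g_B\le\sum_w\sum_{\tau\ne1}i(\tau)$, and always $i(\tau)\le2b_w$. Therefore
$$c=2g_B+\#S\le2e\beta.\tag{5.1}$$

**Proposition 5.1.** *Let $X/K$ be principally polarized, of dimension $\delta\ge2$, and $K$-isogenous to a power of $A$. Suppose that $\beta>0$ and $h(X_{K'})\le\sigma\beta$, with $\sigma\ge1$. Then for some $n\le C_1(\delta,e)\,\sigma^{1+\delta/2}$, a nonzero section of $\Theta^n$ vanishes on $X(K)_{\rm tors}$.*

We first construct a section that is small on $X(K)$ at a ramified place. Put $n_0=2\ell e$.

**Lemma 5.2.** *If $a_w>0$, there is a nonzero $f\in E_{n_0}\otimes\mathbb C_w$ such that $v(f,x)\ge v(f)+a_w$ for all $x\in X(K)$.*

*Proof.* Choose $\tau$ attaining the maximum that defines $a_w$.

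*Step 1: $\tau$ moves some $y\in X[\ell](K'_w)$.* Let $J$ be the absolute Galois group of $K'_w$, and put $V_\ell=V_\ell A$. We claim that $\tau$ acts nontrivially on $V_\ell^J$. If $w\notin S$, this is clear, because $V_\ell^J=V_\ell$.

If $w\in S$, then $i(\tau)\ge2$, so $\tau$ lifts to the absolute wild inertia group. The lift acts on $V_\ell$ nontrivially and with finite order. By the orthogonality theorem [SGA7, IX.2.4], $V_\ell/V_\ell^J$ is dual to a subrepresentation of $V_\ell^J$. If the lift were trivial on $V_\ell^J$, it would be unipotent and hence trivial. This proves the claim.

So $\tau$ acts on the lattice $(T_\ell X)^J$ nontrivially and with finite order. As $\ell\ge3$, it acts nontrivially modulo $\ell$. Finally, $(T_\ell X)^J/\ell$ embeds in $X[\ell](K'_w)$.

*Step 2: a section moved by $\tau$.* The bundle $\Theta^2$ is defined over $K$, being the pullback of the Poincaré bundle along the graph of the polarization. So $\tau$ acts semilinearly on $E=H^0(X_{K'_w},\Theta^{n_0})$ and preserves $v$. We find a nonzero $s\in E$ with
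$$v(\tau s-s)=v(s),\qquad\text{and with }v(s)=0\text{ if }w\notin S.$$

Let $U_y$ be a theta group operator on $E$ lifting translation by $y$. If $w\notin S$, then $v$ is integer-valued on $E\setminus\{0\}$, and we scale $U_y$ to preserve $v$.

The operator $U=\tau U_y\tau^{-1}U_y^{-1}$ is linear, preserves $v$, and lifts a translation of order $\ell$. So $U^\ell$ is a unit scalar. But $U$ is not scalar, because $\Theta^{n_0}$ is very ample. By Hensel's lemma, $U$ is diagonalizable over $K'_w$, with at least two eigenvalues that are distinct modulo $\varpi$. Hence some eigenvector $s_0$ satisfies $v(Us_0-s_0)=v(s_0)$. If $w\notin S$, scale it so that $v(s_0)=0$.

Put $s_1=\tau^{-1}U_y^{-1}s_0$. Then
$$(U-1)s_0=(\tau-1)U_ys_1-U_y(\tau-1)s_1.$$
Both terms on the right have valuation at least $v(s_0)$, so one of them has valuation exactly $v(s_0)$. Thus $s=U_ys_1$ or $s=s_1$ works.

*Step 3.* Put $f=\tau s-s$, and let $x\in X(K)$. Choose a $K$-rational generator $\epsilon$ of the fibre of $\Theta^{n_0}$ at $x$, and write $s(x)=\alpha\epsilon$. Then $f(x)=(\tau\alpha-\alpha)\epsilon$. For all $\alpha\in K'_w$,
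$$\operatorname{ord}_w(\tau\alpha-\alpha)\ge\operatorname{ord}_w\alpha+i(\tau)-1.$$
This proves the lemma when $w\in S$.

If $w\notin S$, a $K$-rational generator of the fibre of $\Theta^2$ has valuation in $\mathbb Z$. The ramification index of $w$ divides $e$, so we can choose $\epsilon$ of valuation $0$. Then $\alpha\in O_w$, and $\operatorname{ord}_w(\tau\alpha-\alpha)\ge i(\tau)=v(f)+a_w$. ∎

**Proof of Proposition 5.1.** Put $\nu=\lceil8\sqrt{n_0\sigma}\,\rceil$. Let $n=N^2$, with $p\nmid N$ and $n>\max(64\sigma,2\nu,2n_0)$. Put $D=n^\delta=\dim E_n$.

Suppose that no nonzero element of $E_n$ vanishes on $X(K)_{\rm tors}$. Take a basis $s_1,\dots,s_D$ as in (4.3). There are then $x_1,\dots,x_D\in X(K)_{\rm tors}$ with
$$\Delta=\det(s_i(x_j))\ne0\quad\text{in }\bigotimes_j\Theta^n|_{x_j}.$$
Write $v(\Delta)=-\log\|\Delta\|$. As in (4.2), $\sum^*v(\Delta)=0$.

At every place, $v(\Delta)\ge\sum_iv(s_i)$. Suppose further that a subspace $W\subset E_n\otimes\mathbb C_w$ satisfies $v(s,x)\ge v(s)+\gamma$ for all $s\in W$ and $x\in X(K)$. Then
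$$v(\Delta)\ge\sum_iv(s_i)+\gamma\dim W.\tag{5.2}$$
To see this, choose a basis $(s'_i)$ that contains a basis of $W$ and is orthogonal for $v$ up to an error $\varepsilon$. Its evaluation determinant has valuation at least $\sum v(s'_i)+\gamma\dim W$. The change-of-basis determinant has valuation at least $\sum v(s_i)-\sum v(s'_i)-D\varepsilon$. Let $\varepsilon\to0$.

Call $w$ *useful* if $b_w>0$ and $R_w^2\le16\sigma b_w$. Lemma 4.2 gives $\sum R_w^2\le8\sigma\beta$, so
$$\sum_{w\text{ useful}}b_w\ge\beta/2.\tag{5.3}$$
We now construct a subspace $W$ at each place above a useful $w$.

*Case 1: $a_w=0$.* Then $w\in S$ and $b_w=1$. Let $y_0$ be a shortest nonzero vector of $Y$, and put $m=|y_0|^2\in\mathbb Z_{>0}$. Since $d(y_0/2,0)=|y_0|/2$, we have $m\le4R_w^2\le64\sigma<n$.

The character $\chi=\langle y_0,\cdot\rangle:\mathbb T\to\mathbb R/\mathbb Z$ vanishes on $\operatorname{trop}X(K)$. It is nontrivial on $\mathbb T[n]$, since $\chi(y_0/n)=m/n$. So at least one third of the points $z\in\Lambda_n$ have $\chi(z)\in[\frac14,\frac34]$. These points are at distance at least $1/(4\sqrt m)$ from $\operatorname{trop}X(K)$.

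Let $W$ be the sum of the corresponding $E_{n,z}$. By (4.1), we get
$$\dim W\ge\frac D3,\qquad\gamma=\frac n{32m}\ge\frac{n\,b_w}{2048\,\sigma}.$$

*Case 2: $a_w>0$.* Then $b_w=a_w$. Take $f$ from Lemma 5.2, and choose $z_0\in\Lambda_{n_0}$ with $v(f_{z_0})=v(f)$. Let $\mathbb B\subset\mathbb T$ be the closed ball of radius $2R_w/\nu$ about $z_0$. By (4.1), on $\mathbb B$ we have
$$\varphi_f\le v(f)+2n_0R_w^2/\nu^2\le v(f)+a_w/2.$$

Put $j=\lfloor n/(2n_0)\rfloor$ and $n'=n-jn_0$. Then $j\ge n/(4n_0)$ and $n'\ge n/2\ge\nu$.

The $\nu^r$ balls of radius $R_w/\nu$ centred on $\mathbb T[\nu]$ cover $\mathbb T$. So one of them contains a proportion at least $\nu^{-r}$ of $\Lambda_{n'}$. A translation by an element of $\mathbb T[n']$ preserves $\Lambda_{n'}$ and moves the centre of that ball to within $R_w/n'$ of $z_0$. Hence $\mathbb B$ also contains a proportion at least $\nu^{-r}$ of $\Lambda_{n'}$.

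Put
$$W=f^j\cdot\bigoplus_{z\in\Lambda_{n'}\cap\mathbb B}E_{n',z}.$$
For nonzero $s$ in this direct sum, some $z\in\mathbb B$ has $\varphi_s(z)=v(s)$. Therefore
$$v(f^js)\le j\varphi_f(z)+\varphi_s(z)\le jv(f)+v(s)+ja_w/2.$$
For $x\in X(K)$, Lemma 5.2 gives $v(f^js,x)\ge jv(f)+v(s)+ja_w$. So we get
$$\dim W\ge\frac D{(2\nu)^\delta},\qquad\gamma=\frac{ja_w}2\ge\frac{n\,b_w}{8n_0}.$$

*Conclusion.* In both cases $\gamma\dim W\ge Dnb_w/(C_2\sigma^{\delta/2})$, with $C_2=C_2(\delta,e)$. Sum over all places, using (5.2), (5.3) and $\kappa\le\sigma\beta$:
$$0={\sum}^*v(\Delta)\ge-D\sigma\beta+\frac{Dn\beta}{2C_2\sigma^{\delta/2}}.$$
Thus $n\le2C_2\sigma^{1+\delta/2}$.

The proposition therefore holds with $n$ the least square prime to $p$ that exceeds both this bound and $\max(64\sigma,2\nu,2n_0)$. One of any two consecutive integers is prime to $p$, so $C_1$ does not depend on $p$. ∎

## 6. Proof of the main results

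We need a simple case of the zero estimates of Masser–Wüstholz and Philippon [Ph].

**Lemma 6.1.** *Let $H/K$ be a nonzero abelian variety with a polarization over $K$ of numerical class $L$. Suppose that $\Gamma=H(K)_{\rm tors}$ lies on an effective divisor of class $nL$ on $H_{\overline K}$. Then there is an abelian subvariety $H_1\subsetneq H$ over $K$ with*
$$[\Gamma:H_1(K)_{\rm tors}]\cdot\deg_LH_1\le n^{\dim H-\dim H_1}\deg_LH.$$

*Proof.* Let $Q$ be the intersection of the supports of all effective divisors of class $nL$ that contain $\Gamma$. This family of divisors is stable under translation by $\Gamma$, so $Q+\Gamma\subset Q$.

If $x\in Q$ and $\mathcal D$ belongs to the family, it follows that $\mathcal D-x$ belongs to the family. Hence $Q+Q\subset Q$. A closed submonoid of an algebraic group is a subgroup, so $Q$ is a proper closed subgroup containing $\Gamma$.

Let $H_1$ be its reduced identity component. By Chow's theorem [Co, §3], $H_1$ is defined over $K^{\rm sep}$. It is Galois stable, so it is defined over $K$. The components of $Q$ are translates of $H_1$, and (F5) for the class $nL$ gives the inequality. ∎

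**Proof of Theorem A.**

*Reductions.* We have $A(K^{1/p^j})\cong A^{(p^j)}(K)$, and $A^{(p^j)}$ is again traceless. So it suffices to bound $K$-rational torsion.

A map of minimal degree $d$ from the curve to $\mathbb P^1$ is separable. Weil restriction along it gives an abelian variety of dimension $gd$ over $k(t)$ with the same group of rational points. It is traceless by adjunction. So we may assume that $K=k(t)$ and $d=1$.

For an abelian subvariety $A_1\subset A$ over $K$, both $A_1$ and $A/A_1$ are traceless, and
$$\#A(K)_{\rm tors}\le\#A_1(K)_{\rm tors}\cdot\#(A/A_1)(K)_{\rm tors}.$$
Since $g^3$ is superadditive, we may assume that $A$ is $K$-simple.

Use the notation of §5, and note that $e\le5^{4g^2}$. Replace $A$ by the variety $A'$ of Theorem C. This changes none of $A(K)$, $K'$, $S$ and $\beta$. Give $Z=(A\times A^\vee)^4$ a principal polarization over $K$, with class $L$.

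*We have $\beta>0$.* Otherwise $S$ is empty and $K'/K$ is unramified. Then $K'=K$ and $c=0$, so $h(Z)=0$. Thus $Z$ extends to a principally polarized abelian scheme of height $0$ over $\mathbb P^1$, with constant $\ell$-torsion. By (F1) it is constant. This contradicts $\mathrm{Tr}_{K/k}A=0$.

*Subvarieties of $Z$.* Let $H\subset Z$ be a nonzero abelian subvariety over $K$. The map $Z^\vee\to H^\vee$ is smooth and surjective, so $\omega_{H^\vee}$ is a subsheaf of $\omega_{Z^\vee}$. The last part of Theorem C gives
$$h(H_{K'})=h(H^\vee_{K'})\le12ga.$$

Apply (F2) to $(H,L|_H)$, and put $X=(H\times H^\vee)^4$. Since $A$ is simple, $X$ is $K$-isogenous to a power of $A$. Its dimension lies between $8$ and $64g$. By (5.1),
$$h(X_{K'})\le96ga\le\sigma\beta,\qquad\text{where }\sigma=192\,e\,g(g+1)p^{g-1}.$$
By Proposition 5.1, $X(K)_{\rm tors}$ lies on a divisor of class $n\Theta$, with
$$n\le n_1:=C_3(g)\,p^{(g-1)(32g+1)}.$$

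Put $\Gamma=H(K)_{\rm tors}$. Pulling back to $H^8$, we find that $\Gamma^8$ lies on a divisor of class $n\sum\mathrm{pr}_i^*L$.

It follows that $\Gamma$ lies on a divisor of class $nL$ in $H$. Indeed, suppose a divisor of class $n\sum\mathrm{pr}_i^*L$ on $H^j$ contains $\Gamma^j$, with $j\ge2$. If it contains $H^{j-1}\times\Gamma$, restrict it to $\{x\}\times H$ for general $x$. Otherwise restrict it to some $H^{j-1}\times\{y\}$, with $y\in\Gamma$, that it does not contain, and induct on $j$.

*Iteration.* Lemma 6.1 thus applies to every nonzero abelian subvariety $H\subset Z$ over $K$, with $n\le n_1$. Start with $H=Z$ and repeat until reaching $0$. The degrees telescope, and we obtain
$$\bigl(\#A(K)_{\rm tors}\bigr)^4\le\#Z(K)_{\rm tors}\le n_1^{8g}\deg_LZ=(8g)!\,n_1^{8g}.$$
Since $2g(g-1)(32g+1)\le64g^3$, the theorem follows. ∎

**Proof of Corollary B.** As above, we may assume that $A$ is $K$-simple. For finite $K$, use the Weil bound.

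For infinite $K$, a separating transcendence basis gives a finitely generated subfield $k_0$ such that $K/k_0$ is regular of transcendence degree one. In part (1), $k_0=\mathbb F_q$ with $q\le p^d$, and $K\overline{k_0}$ has gonality at most $d$.

For a regular extension, the trace commutes with extension of the constant field, and $(\mathrm{Tr}_{K/k_0}A)_K\to A$ has infinitesimal kernel [Co, §6]. Put $A_0=\mathrm{Tr}_{K/k_0}A$.

If $A_0=0$, apply Theorem A over $K\overline{k_0}$. Otherwise $(A_0)_K\to A$ is a purely inseparable isogeny, because $A$ is simple. Torsion points of $A_0$ are algebraic over $k_0$, so
$$A(K^{\rm perf})_{\rm tors}\cong A_0(K^{\rm perf})_{\rm tors}=A_0(k_0^{\rm perf})_{\rm tors}.$$
In part (1), this group has order at most $(1+\sqrt q)^{2g}\le4^gp^{gd}$. Part (2) follows by induction on the transcendence degree. ∎
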